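\documentclass[letterpaper, reqno, 11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Nh}{\widehat{N}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mat}{Mat}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

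\begin{document}

\title{Hyperfiniteness over a subalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a relative form of Connes' theorem that amenable tracial von Neumann algebras are hyperfinite. A subalgebra $P\subset M$ is amenable relative to $N\subset M$ if and only if it can be approximated, inside the amalgamated free product $M*_N(N\ot R)$, by subalgebras that intertwine into $N$. When $N$ is a factor, this means that $P$ can be asymptotically conjugated into $N\ot R$. We show that the free product cannot be omitted and that the approximating subalgebras cannot be chosen increasing.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
Let $(M,\tau)$ be a tracial von Neumann algebra with separable predual and let $P,N\subset M$ be von Neumann subalgebras. The algebra $P$ is \textbf{amenable relative to $N$} if the basic construction $\langle M,e_N\rangle$ carries a state $\varphi$ with
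\[ \varphi|_M=\tau,\qquad \varphi(aT)=\varphi(Ta)\quad (a\in P,\ T\in\langle M,e_N\rangle).\]
This notion is due to Popa \cite{PoCorr} for $P=M$ and to Ozawa and Popa \cite{OP} in general. For groups $H\subset G$, the algebra $L(G)$ is amenable relative to $L(H)$ exactly when $H$ is co-amenable in $G$ \cite{MP}.

For $N=\bbC$, Connes' theorem \cite{Co} identifies amenability with hyperfiniteness. Other conditions in that theorem, such as the F{\o}lner condition and semidiscreteness, have relative versions that are known to characterize relative amenability \cite{AD,BMO,MP}. Hyperfiniteness has been the exception. Hayes \cite[Problem 1]{Hay} asked whether co-amenability of a measured subrelation implies relative hyperfiniteness in some suitable sense. He expected a negative answer, and pointed out that for von Neumann algebras no equivalence between relative amenability and any kind of relative hyperfiniteness had been established. In this paper we settle the question for tracial von Neumann algebras. We give a form of relative hyperfiniteness that is equivalent to relative amenability, and we show that its two natural strengthenings are not. We do not treat the problem for equivalence relations.

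The relative substitute for finite dimensionality comes from Popa's intertwining theory \cite{PoStrong}. Let $\calM\supset M$ be a tracial von Neumann algebra. We call a subalgebra $Q\subset\calM$ \textbf{finite over $N$} if for every $\eps>0$ there are $k\geq1$, a normal $*$-homomorphism $\theta\colon Q\to \Mat_k(N)$ and a partial isometry $w\in \Mat_{1\times k}(\calM)$ such that
\begin{equation}\label{eq:finite}
 xw=w\theta(x)\quad (x\in Q),\qquad \tau(ww^*)>1-\eps.
\end{equation}
We say that $P$ is \textbf{approximately finite over $N$} inside $\calM$ if there are subalgebras $Q_n\subset\calM$, each finite over $N$, with $\|x-E_{Q_n}(x)\|_2\to0$ for all $x\in P$. If the $Q_n$ can be chosen increasing, we say that $P$ is \textbf{hyperfinite over $N$} inside $\calM$. An algebra is finite over $\bbC$ if and only if it is a direct sum of matrix algebras. So for $N=\bbC$ and $P=\calM$ these are the usual notions.

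When $N$ has a large commutant, Popa's proof \cite{PoShort} of Connes' theorem can be adapted, and it gives the following.

\begin{thm}\label{thm:inside}
Let $A\subset M$ be $\mathrm{II}_1$ factors and let $N=A'\cap M$. Then $M$ is amenable relative to $N$ if and only if $M$ is approximately finite over $N$ inside $M$.
\end{thm}

Some hypothesis on $N$ is needed: the conclusion fails for $M=L(F_2)$ and the subfactor given by the kernel of a surjection $F_2\to\bbZ$ (Example \ref{ex:full}). The obstruction is that nothing in $M$ commutes with $N$. We remove it by freely adjoining a copy of the hyperfinite $\mathrm{II}_1$ factor $R$ that does commute with $N$. For the rest of the paper we write
\[\Mt:=M*_N(N\ot R).\]
Our main theorem makes no assumption on the inclusions.

\begin{thm}\label{thm:main}
Let $P,N\subset M$ be as above. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $P$ is amenable relative to $N$.
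\item $P$ is approximately finite over $N$ inside $\Mt$.
\end{enumerate}
If $N$ is a factor, they are also equivalent to:
\begin{enumerate}[\rm(1)]
\setcounter{enumi}{2}
\item There are unitaries $v_n\in\Mt$ such that $\|v_n^*xv_n-E_{N\ot R}(v_n^*xv_n)\|_2\to0$ for all $x\in P$.
\end{enumerate}
\end{thm}

\begin{rmk}
The approximating subalgebras in Theorems \ref{thm:inside} and \ref{thm:main} can be taken to be direct sums of corners of matrix algebras over $N$, together with a scalar summand. Our counterexamples apply to the much wider class defined by \eqref{eq:finite}.
\end{rmk}

Amenable algebras are also characterized by the uniqueness of their embeddings, as in the approximately inner flip of \cite{Co} and in Jung's theorem \cite{Ju}. The proof of Theorem \ref{thm:main} gives a relative statement of this kind.

\begin{cor}\label{cor:unique}
The algebra $M$ is amenable relative to $N$ if and only if the following holds. For any two trace-preserving embeddings $\alpha,\beta\colon M\to\calM$ that agree on $N$, there are unitaries $v_n\in\calM*_N(N\ot R)$ with $\|\alpha(x)-v_n\beta(x)v_n^*\|_2\to0$ for all $x\in M$.
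\end{cor}

Murray and von Neumann \cite{MvN} proved that an approximately finite $\mathrm{II}_1$ factor is generated by an increasing sequence of matrix algebras. This step has no relative version, even after passing to a free product.

\begin{thm}\label{thm:increasing}
The factor $M=L(F_\infty)$ has a mixing subfactor $N$ with the following properties.
\begin{enumerate}[\rm(1)]
\item There are unitaries $t_j\in M$ with $\|x-E_{t_j^*Nt_j}(x)\|_2\to0$ for all $x\in M$. In particular $M$ is approximately finite over $N$ inside $M$, and amenable relative to $N$.
\item For every tracial von Neumann algebra $B\supset N$, the algebra $M$ is not hyperfinite over $B$ inside $M*_NB$. In particular it is not hyperfinite over $N$, either inside $M$ or inside $\Mt$.
\end{enumerate}
\end{thm}

\subsection{Outline of the proof}
We sketch the implication (1)$\Rightarrow$(3) of Theorem \ref{thm:main}. Relative amenability provides a F{\o}lner projection $f\in\langle M,e_N\rangle$. Its range is a right $N$-module that is almost invariant under a given finite set of unitaries $u\in P$. Compressing to this module gives matrices $\pi(u)$ over $N$, which we view as elements of $N\ot R$. A basis of the module gives a vector $\xi$ in a multiple of $L^2(\Mt)\otimes_NL^2(\Mt)$ with $u\xi\approx\xi\pi(u)$.

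We need a unitary in place of this vector. The ultrapower of $\Mt$ contains circular elements $c$ that commute with $N$ and are free from $\Mt$ over $N$. Following Shlyakhtenko \cite{Sh}, we replace each tensor $x\otimes y$ by the operator $xcy$. This turns $\xi$ into an operator $C$ with $uC\approx C\pi(u)$, and we take the polar part of $C$.

The difficulty is that a single F{\o}lner projection may see only a small part of $M$, in which case $C$ has a large kernel. We therefore use all the level sets of an almost invariant density at once, placing them side by side in $R\ot B(\ell^2)$. The resulting vector implements the trace on both sides. This forces $C^*C$ to have one universal distribution, which has no atom at $0$, so the polar part of $C$ is a unitary.

\subsection*{Outline of the paper}
Section \ref{sec:background} collects the results that we quote. Section \ref{sec:inside} contains Theorem \ref{thm:inside} and the example showing that its hypothesis is needed. In Section \ref{sec:bitracial} we pass from vectors to unitaries, and in Section \ref{sec:main} we prove Theorem \ref{thm:main} and Corollary \ref{cor:unique}. Section \ref{sec:increasing} is devoted to Theorem \ref{thm:increasing}.

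\section{Background}
\label{sec:background}

\subsection{Notation}
Apart from ultrapowers, all von Neumann algebras have separable predual. Subalgebras are unital unless we place them in a corner, and $*$-homomorphisms need not be unital. We write $E_B$ for the trace-preserving conditional expectation onto $B$ and $\calM\ominus B$ for its kernel. On matrices, $E_B$ is applied entrywise and the trace $\Tr$ is not normalized. The trace of the basic construction is given by $\Tr(xe_Ny)=\tau(xy)$. We fix matrix algebras $R_1\subset R_2\subset\cdots$ generating $R$, with $R_m\simeq\Mat_{2^m}(\bbC)$.

\subsection{F{\o}lner densities}
The following lemma is standard; compare \cite[Thm 2.1]{OP}.

\begin{lem}\label{lem:density}
Suppose that $P$ is amenable relative to $N$. For every finite set $F$ of unitaries of $P$ and every $\eps>0$ there is a positive $h\in L^1(\langle M,e_N\rangle)$ such that $\Tr(hx)=\tau(x)$ for all $x\in M$ and $\|uhu^*-h\|_1<\eps$ for all $u\in F$.
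\end{lem}
\begin{proof}
Let $\delta>0$. Approximate $\varphi$ by normal states and take convex combinations. This gives a positive $h_0$ of trace one with $\|uh_0u^*-h_0\|_1<\delta$ for $u\in F$, such that $\Tr(h_0\,\cdot)|_M=\tau(a\,\cdot)$ with $\|a-1\|_1<\delta$. Put $g=\min(1,a^{-1/2})$, $y=(1-g^2a)^{1/2}$ and $h=gh_0g+ye_Ny$. Then $\Tr(hx)=\tau(x)$ on $M$, and
\[\|h-h_0\|_1\leq 2\tau(a(1-g)^2)^{1/2}+\tau(y^2)\leq 2\sqrt\delta+\delta.\qedhere\]
\end{proof}

For a positive $h\in L^1$ put $f_t(h)=\mathbf 1_{(t,\infty)}(h)$, so that $h=\int_0^\infty f_t(h)\,dt$. For every unitary $u$, the Powers--St{\o}rmer inequality and Connes' joint distribution lemma \cite[Section 1.2]{Co} give
\begin{equation}\label{eq:connes}
\int_0^\infty\|[u,f_t(h)]\|_2^2\,dt\leq 2\|h\|_1^{1/2}\,\|uhu^*-h\|_1^{1/2}.
\end{equation}

\subsection{Intertwining and mixing}
\label{sec:intertwining}
Let $Q,B\subset\calM$. By Popa's theorem \cite[Thm 2.1, Cor 2.3]{PoStrong}, the following are equivalent, and we write $Q\prec B$ when they hold.
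\begin{enumerate}[(a)]
\item There are a projection $r\in Q$, a normal $*$-homomorphism $\theta\colon rQr\to\Mat_k(B)$ and a nonzero partial isometry $w\in r\Mat_{1\times k}(\calM)$ with $xw=w\theta(x)$ for all $x\in rQr$.
\item The same holds with $r=1$.
\item No sequence of unitaries $a_j\in Q$ satisfies $\|E_B(xa_jy)\|_2\to0$ for all $x,y\in\calM$.
\end{enumerate}
By (c), the relation $Q\prec B$ passes to subalgebras of $Q$. In the situation of (b), the projection $ww^*$ commutes with $Q$ and $w^*w$ commutes with $\theta(Q)$.

A \textbf{null sequence} is a bounded sequence that tends weakly to $0$. The inclusion $B\subset\calM$ is \textbf{mixing} if $\|E_B(xa_jy)\|_2\to0$ for all $x,y\in\calM\ominus B$ and all null sequences $(a_j)$ in $B$. It suffices to check such a limit for $x,y$ in sets with $\|\cdot\|_2$-dense span.

\subsection{Amalgamated free products}
\label{sec:afp}
Let $\calM=M*_NB$. Splitting off the first letter of a reduced word gives an isomorphism of $M$-$B$-bimodules $L^2(\calM)\simeq L^2(M)\otimes_N\calK$, for some $N$-$B$-bimodule $\calK$. Hence $T\mapsto T\otimes1$ is a unital $*$-homomorphism
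\begin{equation}\label{eq:basic}
\langle M,e_N\rangle\to\langle\calM,e_B\rangle\subset\langle\calM,e_N\rangle
\end{equation}
which is the identity on $M$.

By \cite[Thm 1.1]{IPP}, if $Q\subset B$ and $Q\not\prec N$ inside $B$, then $Q'\cap\calM\subset B$. Taking $B=N\ot R$ and $Q=R$, we find that $R'\cap\Mt=N$. In particular
\begin{equation}\label{eq:center}
Z(\Mt)\subset Z(M)\cap N.
\end{equation}

\subsection{Circular elements}
\label{sec:circular}
Let $(c_l)_{l\geq0}$ be a free family of standard circular elements generating an algebra $L$, and let $N\subset D$ be tracial. In $D*_N(N\ot L)$ the $c_l$ form a $D$-valued circular family with covariance
\begin{equation}\label{eq:covariance}
E_D(c_l\,d\,c_m^*)=E_D(c_l^*\,d\,c_m)=\delta_{lm}E_N(d)\qquad(d\in D);
\end{equation}
see \cite{Sh,Sp}. This means that $D$-valued moments are computed by summing over the non-crossing pairings that match starred with unstarred letters, each pairing being evaluated from the inside out using \eqref{eq:covariance}. By multilinearity the same rule applies to any finite sum $C=\sum_ix_ic_{l_i}y_i$ with $x_i,y_i\in D$, with the covariance maps $d\mapsto E_D(CdC^*)$ and $d\mapsto E_D(C^*dC)$.

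\section{Approximation inside $M$}
\label{sec:inside}
In this section we prove Theorem \ref{thm:inside} and then show that it fails for general subfactors. The proof follows Popa's method from \cite{PoShort,PoAmen}. It rests on his \textbf{local quantization principle} \cite[Thm A.1.2]{PoAmen}: if $A\subset M$ are $\mathrm{II}_1$ factors, then for every finite set $Y\subset M$ and every $\delta>0$ there is a nonzero projection $q\in A$ with
\begin{equation}\label{eq:LQ}
\sum_{y\in Y}\|qyq-E_{A'\cap M}(y)q\|_2^2\leq\delta^2\|q\|_2^2.
\end{equation}
We may take $\tau(q)$ as small as we like. Indeed, if we split $q$ into two halves in $A$, then one of the halves again satisfies \eqref{eq:LQ}.

\begin{proof}[Proof of Theorem \ref{thm:inside}]
The ``if'' direction is contained in the implication (2)$\Rightarrow$(1) of Theorem \ref{thm:main}, which we prove directly in Section \ref{sec:easy}. Suppose that $M$ is amenable relative to $N$. Fix $\eps>0$ and a finite set $F=F^*$ of contractions in $M$.

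We claim that for every nonzero projection $r\in M$ there are a projection $p\in\Mat_k(N)$ and a nonzero partial isometry $w\in r\Mat_{1\times k}(M)p$ with the following properties. The projection $w^*w$ commutes with $p\Mat_k(N)p$, and for each $a\in rFr$ there is $\pi(a)\in p\Mat_k(N)p$ with
\begin{equation}\label{eq:local}
\|aw-w\pi(a)\|_2\leq\eps\|w\|_2.
\end{equation}

Write the elements of $rFr$ as linear combinations of unitaries $u\in rMr$. Apply Lemma \ref{lem:density} to the unitaries $u+1-r$, and then apply \eqref{eq:connes} to $rhr$, which has trace $\tau(r)$. For a suitable $t$, the projection $f=f_t(rhr)\leq r$ is nonzero, has finite trace and satisfies
\begin{equation}\label{eq:folner}
\|[a,f]\|_2<\tfrac{\eps}{2}\|f\|_2\qquad(a\in rFr).
\end{equation}

After a small perturbation we may assume that $f=Xe_NX^*$, where $X\in r\Mat_{1\times k}(M)$ and $p:=E_N(X^*X)$ is a projection. To see this, recall that $e_N$ has central support $1$. So up to a small error $f=VV^*$, for a finite row $V$ with $V^*V=p_0e_N$ and $p_0\in\Mat_k(N)$ a projection. Approximate $V$ in $\|\cdot\|_2$ by $Ze_N$ with $Z\in r\Mat_{1\times k}(M)p_0$. Then $b=E_N(Z^*Z)$ is close to $p_0$ in $\|\cdot\|_1$. With $p=\mathbf 1_{[1/2,\infty)}(b)$ and $X=Zpb^{-1/2}$, the partial isometry $Xe_N$ is close to $V$, as required.

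Put $\pi(a)=E_N(X^*aX)$ and $D_a=aX-X\pi(a)$. Then $D_ae_N=(1-f)aXe_N$, so \eqref{eq:folner} gives $\|D_a\|_2<\frac\eps2\|p\|_2$. Choose $q\in A$ as in \eqref{eq:LQ} for the entries of $X^*X$ and of all $D_a^*D_a$, with $\tau(q)\Tr(p)\leq\tau(r)$. As $A$ is a factor commuting with $N$, we have $\tau(nq)=\tau(n)\tau(q)$ for $n\in N$. Therefore
\[\|qX^*Xq-pq\|_2\leq\delta\|q\|_2,\qquad \|D_aq\|_2^2\leq(\|D_a\|_2^2+\delta\sqrt k)\,\|q\|_2^2.\]
Since $M$ is a factor, we can write $Xq=w|Xq|$ with $w^*w=pq$ and $ww^*\leq r$. The inequality $|\sqrt t-1|\leq|t-1|$ gives $\|Xq-w\|_2\leq\delta\|q\|_2$. Hence
\[\|aw-w\pi(a)\|_2\leq\|D_aq\|_2+2\delta\|q\|_2.\]
We have $\|w\|_2=\|p\|_2\|q\|_2$, so \eqref{eq:local} holds once $\delta$ is small enough. This proves the claim.

We now exhaust $1$ by transfinite induction. At stage $j$ we apply the claim to $s_j=1-\sum_{i<j}r_i$, obtain $p_j,w_j,\pi_j$, and put $r_j=w_jw_j^*$. The process stops at a countable ordinal, with $\sum_jr_j=1$. The algebra $Q=\bigoplus_jw_j\Mat_{k_j}(N)w_j^*$ is finite over $N$. For $a\in F$ put $a_j=w_j\pi_j(s_jas_j)w_j^*$. Applying \eqref{eq:local} to $a$ and to $a^*$, we get
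\[\|s_jar_j-a_j\|_2\leq\eps\|r_j\|_2,\qquad\|r_ja(s_j-r_j)\|_2\leq\eps\|r_j\|_2.\]
The decomposition $a=\sum_j\big(s_jar_j+r_ja(s_j-r_j)\big)$ is orthogonal, so $\|a-\sum_ja_j\|_2^2\leq2\eps^2$.
\end{proof}

\begin{ex}\label{ex:full}
Let $F_2=\langle a,b\rangle$ and let $\phi\colon F_2\to\bbZ$ be given by $\phi(a)=1$, $\phi(b)=0$. Put $M=L(F_2)$ and $N=L(\ker\phi)$. Then $M$ is amenable relative to $N$ \cite{MP}. We show that $M$ is not approximately finite over $N$ inside $M$.

The conjugation action of $F_2$ on $\ell^2(F_2\setminus\{1\})$ has a spectral gap \cite{MvN}. So there is a constant $\kappa$ such that any vector there that is moved by at most $\eta$ by both $a$ and $b$ has norm at most $\kappa\eta$. Suppose that $Q\subset M$ is finite over $N$ and that $u_a,u_b$ are within distance $\delta$ of $Q$ in $\|\cdot\|_2$, with $\delta$ small. Every projection $p\in Q'\cap M$ satisfies $\tau(p)(1-\tau(p))\leq4\kappa^2\delta^2$, so none has trace in $[\frac13,\frac23]$. It follows that $Q'\cap M$ has a minimal projection $p$ with $\tau(p)>\frac23$, which must be central. Take $(\theta,w)$ as in \eqref{eq:finite} with $\eps=\frac12$. Then $p\leq ww^*$, and after replacing $w$ by $pw$ we have $ww^*=p$. So $e=w^*w$ is a minimal projection of
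\[\calC=\theta(Q)'\cap\theta(1)\Mat_k(M)\theta(1).\]

The circle acts on $M$ by $\beta_\lambda(u_g)=\lambda^{\phi(g)}u_g$. This action fixes $N$, so it preserves $\calC$. Minimal projections with nonzero product are equivalent, and $\lambda\mapsto\beta_\lambda(e)$ is continuous. Hence there is $s\in\calC$ with $s^*s=e$ and $ss^*=\beta_{-1}(e)$. The partial isometry $y=\beta_{-1}(w)sw^*\in M$ satisfies $y^*y=p$ and $\beta_{-1}(x)y=yx$ for all $x\in Q$. Therefore
\[\|u_ayu_a^*+y\|_2\leq2\delta,\qquad\|u_byu_b^*-y\|_2\leq2\delta.\]
The first inequality gives $|\tau(y)|\leq\delta$. The spectral gap, applied to the absolute values of the Fourier coefficients of $y$, gives $\|y-\tau(y)\|_2\leq2\kappa\delta$. For small $\delta$ this contradicts $\|y\|_2^2>\frac23$.
\end{ex}

\section{Bitracial vectors}
\label{sec:bitracial}
Consider the $\Mt$-$\Mt$-bimodule
\[\calH:=\big(L^2(\Mt)\otimes_NL^2(\Mt)\big)\otimes\ell^2,\]
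where $\langle x\otimes y\otimes\delta_l,\,x'\otimes y'\otimes\delta_m\rangle=\delta_{lm}\,\tau(y'^*E_N(x'^*x)y)$. A vector $\xi\in\calH$ is \textbf{bitracial} if $\langle d\xi,\xi\rangle=\langle\xi d,\xi\rangle=\tau(d)$ for all $d\in\Mt$. In this section we show that an approximate intertwining by such a vector can be realized by a unitary.

\begin{prop}\label{prop:unitary}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $N\subset M$ be any inclusion, let $\xi\in\calH$ be bitracial, and let $(a_i,b_i)$ be finitely many pairs of contractions in $\Mt$ with
\[\|a_i\xi-\xi b_i\|<\delta,\qquad\|a_i^*\xi-\xi b_i^*\|<\delta.\]
Then there is a unitary $v\in\Mt$ with $\|a_iv-vb_i\|_2<\eps$ for all $i$.
\end{prop}

\begin{proof}
Write $D=\Mt$ and fix a free ultrafilter $\omega$. We first find circular elements in $D^\omega$. The algebra $R*L(F_\infty)\simeq L(F_\infty)$ \cite{Dy} embeds in $R^\omega$, and all embeddings of $R$ in $R^\omega$ are unitarily conjugate. So $R^\omega$ contains a free circular family $(c_l)_{l\geq0}$ generating an algebra $L$ that is free from the diagonal copy of $R$. Every trace zero element of $R^\omega$ is represented by a bounded sequence of trace zero elements of $R$. Hence $M$ and $N\ot(R*L)$ are free over $N$ in $D^\omega$. By associativity they generate $D*_N(N\ot L)$, and we are in the setting of Section \ref{sec:circular}.

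For a finite sum $\zeta=\sum_ix_i\otimes y_i\otimes\delta_{l_i}$ with $x_i,y_i\in D$, put
\[C(\zeta)=\sum_ix_ic_{l_i}y_i.\]
By \eqref{eq:covariance} this extends to an isometric map of $D$-$D$-bimodules $\calH\to L^2(D^\omega)$. We claim that $C:=C(\xi)$ is an operator of norm at most $2$ and that
\begin{equation}\label{eq:catalan}
\tau\big((C^*C)^m\big)=\frac1{m+1}\binom{2m}{m}\qquad(m\geq0).
\end{equation}

For a finite sum $\zeta$, let $\eta_1(d)=E_D(C(\zeta)dC(\zeta)^*)$ and $\eta_2(d)=E_D(C(\zeta)^*dC(\zeta))$. Then
\[\langle d\zeta,\zeta\rangle=\tau(\eta_1(1)d),\qquad\langle\zeta d,\zeta\rangle=\tau(\eta_2(1)d).\]
We can approximate $\xi$ by finite sums with $\eta_1(1)\leq1$ and $\eta_2(1)\leq1$, by a standard truncation. Indeed, take any finite sums $\zeta_n\to\xi$. Since $\xi$ is bitracial, the corresponding elements $\alpha_n=\eta_1(1)$ and $\beta_n=\eta_2(1)$ tend to $1$ in $\|\cdot\|_1$. Let $\psi(t)=\min(1,t^{-1/2})$. The finite sums $\psi(\alpha_n)\zeta_n\psi(\beta_n)$ satisfy both bounds. They tend to $\xi$, because $\|(1-\psi(\alpha_n))\zeta_n\|^2\leq\|\alpha_n-1\|_1$, and similarly on the right.

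Let $\zeta$ be a finite sum satisfying the two bounds. The maps $\eta_1,\eta_2$ are completely positive and subunital, and they are adjoint to each other with respect to $\tau$. So they are contractions both in the operator norm and in $\|\cdot\|_2$. Moreover
\[\|1-\eta_j(1)\|_2^2\leq\tau(1-\eta_j(1))=1-\|\zeta\|^2.\]
Every non-crossing pairing of the word $(C(\zeta)^*C(\zeta))^m$ matches starred with unstarred letters, and the number of these pairings is the Catalan number in \eqref{eq:catalan}. Each pairing contributes an element of $D$ that is built from $1$ by taking products and applying the maps $\eta_j$ a total of $m$ times. By induction this element is a contraction, at distance at most $m(1-\|\zeta\|^2)^{1/2}$ from $1$ in $\|\cdot\|_2$. Thus the $m$-th moment of $C(\zeta)^*C(\zeta)$ is at most $4^m$, so $\|C(\zeta)\|\leq2$. Letting $\zeta\to\xi$ proves the claim.

By \eqref{eq:catalan}, the distribution of $C^*C$ is the Marchenko--Pastur law $\mu$ on $[0,4]$, which has no atoms. So $C=v|C|$ for a unitary $v\in D^\omega$. Choose a polynomial $g$, depending only on $\eps$, with $\int|1-\sqrt t\,g(t)|^2d\mu(t)<(\eps/4)^2$. Then $\|v-Cg(C^*C)\|_2<\eps/4$. Our hypothesis says that $\|a_iC-Cb_i\|_2<\delta$ and $\|C^*a_i-b_iC^*\|_2<\delta$. Moving $a_i$ through one letter at a time, we get
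\[\|a_iC(C^*C)^m-C(C^*C)^mb_i\|_2\leq(2m+1)4^m\delta.\]
For $\delta$ small in terms of $g$, it follows that $\|a_iv-vb_i\|_2<\eps$. Finally, represent $v$ by a sequence of unitaries of $D$ and take a suitable term.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:main}

\subsection{From approximate finiteness to amenability}
\label{sec:easy}
We begin with (2)$\Rightarrow$(1). Let $Q_n\subset\Mt$ be the approximating subalgebras, and choose $(\theta_n,w_n)$ as in \eqref{eq:finite} with $\eps=1/n$. The positive element $T_n=w_ne_Nw_n^*\in\langle\Mt,e_N\rangle$ commutes with $Q_n$. So the functional $\varphi_n=\Tr(T_n\,\cdot)$ is $Q_n$-central. Its restriction to $\Mt$ is $\tau(w_nw_n^*\,\cdot)$, which is at most $\tau$. By the Cauchy--Schwarz inequality,
\[|\varphi_n(aT-Ta)|\leq2\|T\|\,\|a-E_{Q_n}(a)\|_2\qquad(a\in P,\ T\in\langle\Mt,e_N\rangle).\]
Any weak$^*$ limit point of $(\varphi_n)$ is therefore a $P$-central state extending $\tau$. Pulling it back along \eqref{eq:basic} gives (1).

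\subsection{Amplifications}
Let $\calS=R\ot B(\ell^2)$, with matrix units $(e_{ij})_{i,j\geq0}$ in $B(\ell^2)$ and the trace normalized by $\Tr(e_{00})=1$. Put $\Nh=N\ot\calS\subset\Mt\ot B(\ell^2)$. We identify $\Mt$ with the corner of $\Mt\ot B(\ell^2)$ cut out by $e_{00}$. An \textbf{amplification} is a subalgebra of $\Mt$ of the form
\[Q=w\Nh w^*,\qquad\text{where } w\in\Mt\ot B(\ell^2),\quad ww^*=e_{00},\quad p:=w^*w\in\Nh.\]
The algebra $N\ot R$ is an amplification, and a unitary conjugate of an amplification is again one.

\begin{lem}\label{lem:amplification}
Every amplification is approximately finite over $N$ inside $\Mt$.
\end{lem}
\begin{proof}
The center of $\Nh$ is $Z(N)$. Let $d\in L^1(Z(N))$ be the center-valued trace of $p$. Expanding $d$ in binary, write $d=\sum_{i\geq0}2^{-m_i}z_i$ with projections $z_i\in Z(N)$ and integers $m_i\geq1$. Choose projections $q_i\in R_{m_i}$ of trace $2^{-m_i}$. Then $p$ is equivalent in $\Nh$ to $\sum_iz_i\otimes q_i\otimes e_{ii}$. After changing $w$, we may assume that $p$ is equal to this sum.

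Let $p_k$ be the sum of the terms with $i<k$. For $m\geq\max_{i<k}m_i$ put
\[Q_{k,m}=wp_k\big(N\otimes R_m\ot B(\ell^2)\big)p_kw^*+\bbC(1-wp_kw^*).\]
These algebras approximate $Q$ as $k,m\to\infty$, so it remains to see that they are finite over $N$. Let $(\epsilon_{ab})$ be matrix units of $R_m$, and let $\rho$ be the row with entries $\epsilon_{a1}\otimes e_{i0}$, for $1\leq a\leq2^m$ and $i<k$. For $x\in N\otimes R_m\otimes\Mat_k(\bbC)$ we have $x\rho=\rho\theta(x)$, where $\theta$ is the usual identification with $\Mat_{2^mk}(N)$. The row $(wp_k\rho,\ 1-wp_kw^*)$ has entries in $\Mt$, has left support $1$, and satisfies \eqref{eq:finite} for $Q_{k,m}$.
\end{proof}

The lemma shows in particular that (3) implies (2).

\subsection{Construction of bitracial vectors}

\begin{lem}\label{lem:vector}
Suppose that $P$ is amenable relative to $N$. Let $F=F^*$ be a finite set of unitaries of $P$ and let $\delta>0$. Then there are an amplification $Q$, a bitracial vector $\xi\in\calH$ and contractions $\pi(u)\in Q$ such that
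\[\pi(u^*)=\pi(u)^*,\qquad\|u\xi-\xi\pi(u)\|<\delta\qquad(u\in F).\]
If $N$ is a factor, we can take $Q=N\ot R$.
\end{lem}

\begin{proof}
Take $h$ from Lemma \ref{lem:density}, with $2\sqrt\eps<\delta^2$. Put $\calB=\langle M,e_N\rangle\ot\calS$ with the product trace, and fix a trace-preserving embedding $L^\infty(0,\infty)\subset\calS$. The function $t\mapsto f_t(h)$ defines a single projection $f\in\calB$. By the choice of $h$ and by \eqref{eq:connes},
\begin{equation}\label{eq:f}
\Tr(fx)=\tau(x)\quad(x\in M),\qquad\|[u,f]\|_2<\delta\quad(u\in F).
\end{equation}

The projection $e=e_N\otimes1$ is properly infinite and has central support $1$. Also $e\calB e=\Nh e$, and the map $b\mapsto be$ preserves the trace of $\Nh$. So there are a partial isometry $V\in\calB$ and a projection $p\in\Nh$ with
\[VV^*=f,\qquad V^*V=pe.\]
Let $z\in Z(\Mt)$. By \eqref{eq:center}, $z$ commutes with $M$ and with $e_N$, so it is central in $\calB$. Hence $\Tr(pz)=\Tr(fz)=\tau(z)$. Thus $p$ and $e_{00}$ have the same center-valued trace in $\Mt\ot B(\ell^2)$, and we can choose $w$ with $w^*w=p$ and $ww^*=e_{00}$. Put $Q=w\Nh w^*$. If $N$ is a factor, then so is $\Nh$. In that case we can choose $V$ so that $p=e_{00}$, and take $w=e_{00}$.

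We now move $V$ into $\calH$. The space $L^2(\calB)pe$ contains $V$, and it is densely spanned by the vectors
\[\zeta(x,l,s)=(xe_N\otimes e_{l0})\,s,\qquad x\in M,\quad l\geq0,\quad s\in e_{00}\Nh p.\]
Note that $sw^*\in\Mt$. Define
\[\iota(\zeta(x,l,s))=x\otimes sw^*\otimes\delta_l\in\calH.\]
Let $\zeta=\zeta(x,l,s)$ and $\zeta'=\zeta(x',m,s')$. For $d,d'\in\Mt$ we have
\begin{equation}\label{eq:coefficients}
\langle d\,\iota(\zeta)\,d',\iota(\zeta')\rangle=\delta_{lm}\,\tau\big(w\,s'^*E_N(x'^*dx)\,s\,w^*d'\big).
\end{equation}
For $d=d'=1$ the right-hand side equals $\langle\zeta,\zeta'\rangle$. So $\iota$ extends to an isometry $L^2(\calB)pe\to\calH$. It satisfies $\iota(x\zeta b)=x\,\iota(\zeta)\,wbw^*$ for $x\in M$ and $b\in p\Nh p$.

Put $\xi=\iota(V)$. Since $s'^*E_N(x'^*dx)s\in p\Nh p$, the right-hand side of \eqref{eq:coefficients} does not change if we replace $d$ by $E_M(d)$ or $d'$ by $E_Q(d')$. By continuity the same is true for $\langle d\xi d',\xi\rangle$. Let $d\in\Mt$ and write $E_Q(d)=wbw^*$ with $b\in p\Nh p$. Using \eqref{eq:f}, we get
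\[\langle d\xi,\xi\rangle=\Tr(fE_M(d))=\tau(d),\qquad\langle\xi d,\xi\rangle=\Tr(V^*Vb)=\Tr(b)=\tau(d).\]
So $\xi$ is bitracial.

Finally, for $u\in F$ define $b_u\in p\Nh p$ by $b_ue=V^*uV$, and put $\pi(u)=wb_uw^*$. Then $\pi(u)$ is a contraction, $\pi(u^*)=\pi(u)^*$, and
\[\|u\xi-\xi\pi(u)\|=\|uV-Vb_u\|_2=\|(1-f)uf\|_2<\delta.\qedhere\]
\end{proof}

\subsection{End of the proof}
Assume (1). Let $F=F^*$ be a finite set of unitaries of $P$, let $\eps>0$, and take $\delta$ from Proposition \ref{prop:unitary}. Apply Lemma \ref{lem:vector}, and then apply the proposition to the pairs $(u,\pi(u))$. We obtain an amplification $Q$ and a unitary $v\in\Mt$ with
\[\|u-v\pi(u)v^*\|_2<\eps,\qquad\pi(u)\in Q\qquad(u\in F).\]
Now let $F$ increase to a $\|\cdot\|_2$-dense set of unitaries of $P$ and let $\eps\to0$. Lemma \ref{lem:amplification}, applied to $vQv^*$, gives (2). If $N$ is a factor, then $Q=N\ot R$ and we get (3). \qed

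\begin{proof}[Proof of Corollary \ref{cor:unique}]
Suppose that $M$ is amenable relative to $N$. Identify $N$ with its common image under $\alpha$ and $\beta$, and form $\calH$ for the inclusion $N\subset\calM$. The map $xe_Ny\mapsto\alpha(x)\otimes\beta(y)\otimes\delta_0$ extends to an isometry $L^2(\langle M,e_N\rangle)\to\calH$. Let $\xi$ be the image of $h^{1/2}$, with $h$ as in Lemma \ref{lem:density}. The coefficient $\langle d\xi d',\xi\rangle$ depends only on $E_{\alpha(M)}(d)$ and $E_{\beta(M)}(d')$, so $\xi$ is bitracial. By the Powers--St{\o}rmer inequality, $\|\alpha(u)\xi-\xi\beta(u)\|^2\leq\|uhu^*-h\|_1$ for every unitary $u\in M$. Proposition \ref{prop:unitary} now gives the unitaries $v_n$.

Conversely, let $\alpha,\beta$ be the two canonical embeddings into $\calM=M*_NM$. Then
\[\calM*_N(N\ot R)=\alpha(M)*_NB,\qquad B=\beta(M)*_N(N\ot R).\]
Using \eqref{eq:basic}, define states on $\langle M,e_N\rangle$ by $\varphi_n(T)=\langle(T\otimes1)v_n,v_n\rangle$. They restrict to $\tau$ on $M$. The operator $T\otimes1$ commutes with right multiplication by $\beta(M)$, so for every unitary $u\in M$ we have
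\[|\varphi_n(u^*Tu)-\varphi_n(T)|\leq2\|T\|\,\|\alpha(u)v_n-v_n\beta(u)\|_2\to0.\]
Any weak$^*$ limit point of $(\varphi_n)$ is $M$-central.
\end{proof}

\section{Increasing unions}
\label{sec:increasing}
In this section we prove Theorem \ref{thm:increasing}. Monod and Popa \cite{MP} obtain co-amenable subgroups by making the conjugates of a subgroup exhaust a larger group. We do the same with conjugates that are slightly perturbed. The perturbations make the inclusion mixing, and mixing then forces all the terms of an increasing sequence to share one intertwiner.

\subsection{Mixing inclusions}

\begin{lem}\label{lem:mixing}
\begin{enumerate}[\rm(1)]
\item If $A\subset B$ and $B\subset C$ are mixing, then so is $A\subset C$.
\item If $A\subset C$ is mixing and $A\subset D$, then $D\subset C*_AD$ is mixing. In particular a free factor is mixing.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), split $x,y\in C\ominus A$ into their components in $B\ominus A$ and in $C\ominus B$. The two cross terms in $E_A(xa_jy)$ vanish, and the other two terms tend to $0$ by hypothesis.

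For (2), it suffices to take reduced words $x=x'cd$ and $y=d'c'y'$, where $d,d'\in D$, the letter $c$ is the last letter of $x$ from $C\ominus A$, and $c'$ is the first such letter of $y$. Let $(a_j)$ be a null sequence in $D$. Reduced words containing a letter from $C\ominus A$ are killed by $E_D$, so
\[E_D(xa_jy)=E_D\big(x'\,E_A(c\,E_A(da_jd')\,c')\,y'\big).\]
This tends to $0$ because $E_A(da_jd')$ is a null sequence in $A$.
\end{proof}

We call two subalgebras $A,B\subset C$ \textbf{transverse} if $\|E_B(xa_jy)\|_2\to0$ for all $x,y\in C$ and all null sequences $(a_j)$ in $A$, and the same holds with $A$ and $B$ exchanged. This property passes to subalgebras of $A$ and $B$.

For a real Hilbert space $H$, let $\Gamma(H)\simeq L(F_{\dim H})$ be the algebra generated by the free semicircular system over $H$ \cite{VDN}. Its $L^2$-space is the full Fock space $\calF(H)$. Orthogonal subspaces give free subalgebras, and for $K\subset H$ the expectation onto $\Gamma(K)$ acts by the projection $P_K$ on every tensor factor.

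\begin{lem}\label{lem:fock}
If $K,L\subset H$ are finite-dimensional and $K\cap L=0$, then $\Gamma(K)$ and $\Gamma(L)$ are transverse in $\Gamma(H)$.
\end{lem}
\begin{proof}
Choose $0<\kappa<1$ with $\|P_KP_L\|\leq\kappa$. Let $x,y$ be monomials of degree at most $r$ in the semicircular generators. Multiplication by $x$ on the left and by $y$ on the right creates or annihilates at most $r$ letters at each end of a tensor. So for $d\geq4r$ it maps $L^{\otimes d}$ into
\[\bigoplus_{|d'-d|\leq2r}H^{\otimes r}\otimes L^{\otimes(d'-2r)}\otimes H^{\otimes r}.\]
On this space the projection onto $\calF(K)$ has norm at most $\kappa^{d-4r}$. Each $L^{\otimes d}$ is finite-dimensional, so $a\mapsto E_{\Gamma(K)}(xay)$ is a compact operator on $\calF(L)$. It therefore sends null sequences to sequences that tend to $0$ in norm.
\end{proof}

\begin{lem}\label{lem:gluing}
Let $A,B\subset C$ be mixing and transverse, and let $t$ be a Haar unitary free from $C$. Then $X=A\vee tBt^*$ is mixing in $C*W^*(t)$.
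\end{lem}
\begin{proof}
The algebras $C_n=t^nCt^{-n}$, for $n\in\bbZ$, are free. They generate an algebra $\calA$ with $C*W^*(t)=\calA\rtimes\bbZ$. We have $X=X_0*X_1$ with $X_0=A\subset C_0$ and $X_1=tBt^*\subset C_1$. Put $X_n=\bbC$ for all other $n$. By Lemma \ref{lem:mixing}(2), each inclusion in the chain
\[X\subset C_0*X_1\subset C_0*C_1\subset\calA\]
is mixing, so $X\subset\calA$ is mixing. It remains to show that
\begin{equation}\label{eq:shifted}
\|E_Y(xa_jy)\|_2\to0\qquad(x,y\in\calA)
\end{equation}
whenever $Y=t^gXt^{-g}$ with $g\neq0$ and $(a_j)$ is a null sequence in $X$.

The algebra $Y$ is a free product of subalgebras $Y_n\subset C_n$, and $E_Y$ acts on reduced words letter by letter. At least one of $Y_0,Y_1$ is $\bbC$. For $n=0,1$, the algebra $Y_n$ is either $\bbC$ or transverse to $X_n$ in $C_n$.

Call a reduced word \emph{special} if it is empty or if its first letter lies in $C_n\ominus X_n$ for some $n$. The products of elements of $X$ with special words span a dense subspace of $\calA$. Absorbing elements of $X$ into $a_j$, we may assume in \eqref{eq:shifted} that $x^*$ and $y$ are special. Let $a$ be a reduced word of length at least two in $X_0*X_1$. Since $C_n\ominus X_n$ is an $X_n$-bimodule, $xay$ is a reduced word after merging at most one pair of letters at each end of $a$. It has letters in both $C_0$ and $C_1$, so $E_Y(xay)=0$. We may therefore replace $a_j$ by $E_{X_0}(a_j)+E_{X_1}(a_j)-\tau(a_j)$. This reduces \eqref{eq:shifted} to null sequences in a single $X_n$, with $n\in\{0,1\}$.

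Write $x=x'c$ and $y=c'y'$, where $c,c'\in C_n$ and $x',y'$ are reduced words, possibly empty, such that $x'$ does not end and $y'$ does not begin in $C_n$. Put $z_j=ca_jc'$. Then $\tau(z_j)\to0$, and
\[E_Y\big(x'(z_j-\tau(z_j))y'\big)=E_Y(x')\,E_{Y_n}(z_j-\tau(z_j))\,E_Y(y').\]
The middle factor is $0$ if $Y_n=\bbC$. Otherwise it tends to $0$ by transversality.
\end{proof}

The last lemma is a form of Popa's control of intertwiners by mixing \cite[Section 3]{PoStrong}.

\begin{lem}\label{lem:control}
Let $B\subset\calM$ be mixing and let $Q$ be a diffuse tracial von Neumann algebra. Let $\theta\colon Q\to\Mat_k(B)$ and $\theta'\colon Q\to\Mat_l(B)$ be normal $*$-homomorphisms. If $Z\in\theta(1)\Mat_{k\times l}(\calM)$ satisfies $\theta(x)Z=Z\theta'(x)$ for all $x\in Q$, then $Z$ has entries in $B$.
\end{lem}
\begin{proof}
The matrix $Z_0=Z-E_B(Z)$ satisfies the same hypotheses. For a null sequence of unitaries $a_j\in Q$ we have
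\[E_B(Z_0^*\theta(a_j)Z_0)=E_B(Z_0^*Z_0)\,\theta'(a_j).\]
The left-hand side tends to $0$ in $\|\cdot\|_2$. Since $Z_0\theta'(1)=Z_0$, the right-hand side has constant norm $\|E_B(Z_0^*Z_0)\|_2$. Hence $Z_0=0$.
\end{proof}

\subsection{Construction of the subfactor}
Let $H$ have orthonormal basis $e_1,e_2,\ldots$, let $H_d$ be the span of the first $d$ basis vectors, and put $M=\Gamma(H)\simeq L(F_\infty)$. Set $d_0=1$ and $d_{j+1}=2d_j+1$, and define
\[M_j=\Gamma(H_{d_j}),\qquad K_j=\operatorname{span}\{e_i+2^{-j}e_{d_j+i}: i\leq d_j\}\subset H_{2d_j}.\]
Let $t_j$ be a Haar unitary generating $\Gamma(\bbR e_{d_{j+1}})$, so that $M_{j+1}=\Gamma(H_{2d_j})*W^*(t_j)$. Put
\[N_0=\bbC,\qquad N_{j+1}=N_j\vee t_j\Gamma(K_j)t_j^*\subset M_{j+1},\qquad N=\bigvee_jN_j.\]
The algebra $t_i\Gamma(K_i)t_i^*$ is free from $M_i$. Hence for each $j$, the algebra $M_j$ and the algebras $t_i\Gamma(K_i)t_i^*$ with $i\geq j$ form a free family. In particular $N\simeq L(F_\infty)$, and $N\neq M$ because $N$ is free from $M_0$.

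The projections $P_{K_j}$ tend strongly to $1$, and $t_j^*Nt_j$ contains $\Gamma(K_j)$. This gives part (1) of Theorem \ref{thm:increasing}.

We show by induction that $N_j\subset M_j$ is mixing. This is trivial for $j=0$. If it holds for $j$, then $N_j$ and $\Gamma(K_j)$ are both mixing in $\Gamma(H_{2d_j})$, by Lemma \ref{lem:mixing}. They are transverse by Lemma \ref{lem:fock}, since $K_j\cap H_{d_j}=0$. So Lemma \ref{lem:gluing} shows that $N_{j+1}\subset M_{j+1}$ is mixing. By the freeness noted above, $M_j\vee N=M_j*_{N_j}N$. So $N\subset M_j\vee N$ is mixing for every $j$, by Lemma \ref{lem:mixing}(2). These algebras increase to $M$, and hence $N\subset M$ is mixing.

\subsection{End of the proof of Theorem \ref{thm:increasing}}
Let $B\supset N$ and $\calM=M*_NB$. By Lemma \ref{lem:mixing}(2), the inclusion $B\subset\calM$ is mixing. Suppose that $Q_1\subset Q_2\subset\cdots$ are finite over $B$ and that $M\subset\bigvee_nQ_n$. If all the $Q_n$ were atomic, then $M$ would be amenable. So there are $n$ and a nonzero central projection $z\in Q_n$ such that $Q_nz$ is diffuse. Choose $(\theta,w)$ as in \eqref{eq:finite} for $Q_n$, such that the partial isometry $v=zw\in\Mat_{1\times k}(\calM)$ is nonzero.

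Let $m\geq n$ and let $(\theta',w')$ be as in \eqref{eq:finite} for $Q_m$. The matrix $Z=v^*w'$ satisfies $Z=\theta(z)Z$ and $\theta(x)Z=Z\theta'(x)$ for all $x\in Q_nz$. By Lemma \ref{lem:control} it has entries in $B$. Therefore
\[v^*y\,w'w'^*v=Z\theta'(y)Z^*\in\Mat_k(B)\qquad(y\in Q_m).\]
Letting $\tau(w'w'^*)\to1$ and then $m\to\infty$, we get $v^*Mv\subset\Mat_k(B)$.

Let $r=vv^*$ and let $M^+$ be the von Neumann algebra generated by $M$ and $r$. The corner $rM^+r$ is generated by $rMr$. So $x\mapsto v^*xv$ is a normal $*$-homomorphism $rM^+r\to\Mat_k(B)$, with intertwiner $v$. Thus $M^+\prec B$, and consequently $M\prec B$. By Section \ref{sec:intertwining}, there are a normal $*$-homomorphism $\sigma\colon M\to\Mat_l(B)$ and a nonzero partial isometry $s\in\Mat_{1\times l}(\calM)$ with $xs=s\sigma(x)$ for all $x\in M$.

Apply Lemma \ref{lem:control} to the inclusion $N\subset B$ and to $\sigma|_N$. It shows that $s$ has entries in $B$. Take a nonzero $x\in M\ominus N$. The row $xs=s\sigma(x)$ has entries in $B$, while $E_B(xs)=E_B(x)s=0$. So $xss^*=0$. This is impossible, because $M$ is a factor and $ss^*$ is a nonzero projection commuting with $M$. \qed

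\end{document}
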